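\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\MC}{\textsf{Max-Cut}}
\newcommand{\MTwo}{\textsf{Max-2-SAT}}
\newcommand{\MThree}{\textsf{Max-3-SAT}}

\title{Beating Grover Search for Max-Cut and Max-3-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \emph{exact quantum optimization} over $n$ Boolean variables. Grover search finds an optimum in time $O^*(2^{n/2})$, and the question is whether this exponent can be lowered for all instances of a problem. We show that, for an absolute constant $\eps>0$, quantum time $O^*(2^{(1/2-\eps)n})$ suffices for:
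\begin{enumerate}
\item maximizing any integer polynomial of degree at most three, and so for QUBO and Ising ground states,
\item weighted \MC, \MTwo{} and \MThree{} with any number of constraints, and
\item the same problems subject to linear equations, such as minimum bisection and densest $k$-subgraph.
\end{enumerate}
(Here $O^*$ hides factors polynomial in the input length. Time counts elementary gates, and no quantum random access memory is used.) Earlier improvements over Grover search for these problems assume that the instance is sparse, or regular with a large optimum, or has few near-optimal assignments [Hastings 2018; Dalzell et al.\ 2023; Le Gall and Tamaki 2026]. We make no assumption on the instance. The constant $\eps$ is extremely small.

The main tool is a \emph{sparsification} step that branches until blocks of variables almost stop interacting. It rests on a structural fact: a cubic polynomial with many near-optimal assignments is nearly separable on a large product set. A \emph{randomized branching rule} then confines exhaustive search to an exponentially small fraction of the branches.
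\end{abstract}

\section{Introduction}

\MC, \MTwo{} and \MThree{} are basic test cases both for exact exponential algorithms and for quantum optimization. Each asks for the maximum of a polynomial of degree at most three over the Boolean cube. Grover search~\cite{Grover,DH} solves them in time $O^*(2^{n/2})$ while treating the objective as a black box. It is natural to ask whether a quantum algorithm can gain anything from the low degree in the worst case.

Classical algorithms do gain from it. Williams~\cite{Williams} solved \MC{} and \MTwo{} in time $O^*(2^{\omega n/3})$, where $\omega$ is the matrix multiplication exponent. With recent progress on $\omega$ and on clique detection, the exponent is now slightly below $3/4$ (see the account in~\cite{Ring}). For \MThree{} the $2^n$ barrier fell this year~\cite{Fischer,ALPPW,CIMY}, and $O(2^{0.9601n})$ is known~\cite{Rect}. These algorithms compute large sums by algebraic identities, and no quadratic quantum speedup is known for them. Nor do they help as subroutines. Running Grover search over $n-k$ variables and a $2^{ck}$ time algorithm on the rest beats $2^{n/2}$ only if $c<1/2$.

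On the quantum side, the short-path algorithm of Hastings~\cite{Hastings} and its successor by Dalzell, Pancotti, Campbell and Brand\~ao~\cite{DPCB} run in time $O^*(2^{(1/2-c)n})$ under a condition. For homogeneous objectives, the condition is that only an exponentially small fraction of the assignments come within a factor $1-\eta$ of the optimum, for a constant $\eta>0$. For general constraints, $c$ depends on the regularity of the instance and on the margin of the optimum over a random assignment. Le Gall and Tamaki~\cite{LT} improved these bounds by a classical sample-and-search method combined with amplitude amplification, and Ozgul and Chakrabarti~\cite{OC} obtained further speedups for instances with such a margin.

These conditions fail on simple inputs. If the balance constraint of minimum bisection is written as a large quadratic penalty, then a constant fraction of all assignments is near-optimal in the above sense, and the real problem lives at a much smaller scale. An instance may contain many such scales. To our knowledge, no worst-case bound $O^*(2^{(1/2-\eps)n})$ was known even for unweighted \MC. In this paper we prove one.

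\subsection*{Our Results.}

Our main result is the following.

\begin{theorem}\label{thm:main}
There are a constant $\eps>0$ and a quantum algorithm that, given a polynomial $f$ of degree at most three with integer coefficients, finds a maximizer of $f$ over $\pmo^n$ with probability at least $2/3$ in time $O^*(2^{(1/2-\eps)n})$. It uses $O^*(2^{n/1000})$ qubits and no quantum random access memory.
\end{theorem}

The coefficients are given in binary and may be exponentially large. The theorem is qualitative: our proof gives $\eps=4^{-10^{170}-1}$, which we have not tried to optimize.

The plan resembles that of the exponential-time approximation algorithms of Bansal, Chalermsook, Laekhanukit, Nanongkai and Nederlof~\cite{BCLNN}. They branch until the instance is sparse, and then apply an approximation algorithm that is better on sparse instances. They also spend the slack of the approximation on a randomized rule that explores the costly branch only rarely.

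An exact problem seems to offer no slack, so we first create some. Evaluate $f$ on $2^{\Theta(n)}$ random points, with a very small constant in the exponent, and let $\Delta$ be the gap between the optimum and the best value seen. Only an exponentially small fraction of all points beat the sample. So an additive error much smaller than $\Delta$ is affordable: it leaves few candidates, and these can be searched exhaustively.

The sample also shows that \emph{many} points are within $\Delta$ of the optimum, and this is what lets us sparsify. Since $\max f-f$ is a nonnegative cubic that is small on a large set, there is a large product set on which $f$ is a sum of functions of single blocks, up to error $\Delta/1000$. This product set need not contain the optimum. However, any two restrictions of $f$ to the same free variables differ by a polynomial of lower degree. We can therefore cut almost the whole cube into product sets on which the interactions between blocks have degree two, up to a small error. A second round removes the interactions altogether. In each round a branch is searched exhaustively if its own random sample beats that of its parent, which is rare. Unlike the algebraic algorithms, this procedure is a search through a tree of constant depth, and amplitude amplification speeds it up quadratically.

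Theorem~\ref{thm:main} applies directly to constraint satisfaction.

\begin{corollary}\label{cor:csp}
Given any set of integer-weighted constraints on $n$ Boolean variables, each on at most three variables, an optimal assignment can be found in quantum time $O^*(2^{(1/2-\eps)n})$. This includes weighted \MC, \MTwo{} and \MThree.
\end{corollary}

As there is no condition on the scale of the coefficients, we may also add hard constraints.

\begin{corollary}\label{cor:lin}
A cubic integer polynomial can be maximized over $\{x\in\pmo^n: Ax=h\}$, for any integer matrix $A$ and vector $h$, in quantum time $O^*(2^{(1/2-\eps)n})$. This includes weighted minimum bisection, maximum bisection and densest $k$-subgraph.
\end{corollary}

\subparagraph*{Further related results}
Sparse instances are much easier. After the refutation of the Exponential Time Hypothesis~\cite{ETH}, unweighted instances with $O(n)$ constraints can be solved in time $2^{o(n)}$. This does not cover dense instances, for which no analogue of the Sparsification Lemma is known~\cite{Majdoddin,Ring}. Our sparsification is of a different kind, as it does not reduce the number of constraints. Quantum bounds for \MC{} in terms of the number of edges appear in~\cite{Senge}, and classical algorithms for semi-random instances in~\cite{Semi}. Our proofs use none of these results.

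Several ingredients have earlier sources. The use of a small near-optimal set as a filter is from~\cite{Hastings,DPCB,LT}. The counting in Lemma~\ref{lem:pieces} is in the spirit of Ruzsa's covering argument and of the additive lemma of Nederlof, Pawlewicz, Swennenhuis and W\k{e}grzycki~\cite{NPSW}. Two-level amplitude amplification is from Buhrman et al.~\cite{Buhrman}. Avoiding random access by reading tables only in an outer loop is similar to the approach of Chailloux, Naya-Plasencia and Schrottenloher~\cite{CNS}.

\section{Preliminaries}

Polynomials on $\pmo^n$ are written in multilinear form. For $F\subseteq[n]$, $x_F$ is the restriction of $x$ to $F$, and $(y,w)$ joins assignments to disjoint sets of variables.

Let $F_1,\dots,F_m\subseteq[n]$ be disjoint \emph{blocks}, let $z$ assign all other variables, and let the sets $Y_i\subseteq\pmo^{F_i}$ have a common size $N$ that is a power of two. We call $R=\{z\}\times Y_1\times\dots\times Y_m$ a \emph{box}. The $Y_i$ are stored as ordered \emph{tables}, so the points of $R$ are addressed by index vectors in $[N]^m$. A function is \emph{separable} if it has the form $\sum_i\phi_i(x_{F_i})$. Affine functions are separable.

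We use Hoeffding's bound in the form $\Pr[\mathrm{Bin}(k,1/2)<k/4]\le e^{-k/8}$, and two other standard inequalities. The first follows by applying Cauchy--Schwarz once for each block.

\begin{lemma}[Box inequality, see~\cite{Erdos}]\label{lem:box}
Let $A$ contain a $\mu$ fraction of a box $R$ with $m$ blocks, and let $x,x'\in R$ be independent and uniform. With probability at least $\mu^{2^m}$, the set $A$ contains every point of $R$ that agrees on each block with $x$ or with $x'$.
\end{lemma}

\begin{lemma}[Bonami, see {\cite[Chapter 9]{OD}}]\label{lem:bonami}
A polynomial $G$ of degree at most $d$ in independent uniform signs satisfies $(\E G^2)^{1/2}\le 3^d\,\E|G|$.
\end{lemma}

A quantum algorithm is a classical randomized algorithm that writes down and runs circuits over a fixed finite gate set. Its time is the number of classical steps plus the number of gates. A classical random access algorithm with running time $T$, which includes reading its input, becomes a reversible circuit with $O^*(T^2)$ gates if each memory access is replaced by a scan. In this paper, input registers are read-only and may be in superposition.

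\begin{lemma}[Amplitude amplification, \cite{BBHT,BHMT}]\label{lem:aa}
Let $U$ be a circuit with $T$ gates that produces an output and a success bit, and let $0<p\le1$. There is a circuit with $O(T/\sqrt p)$ gates that succeeds with probability at least $1/2$ on every input on which $U$ succeeds with probability at least $p$. Conditioned on success, its output is distributed as that of $U$. It uses a constant number of copies of the workspace of $U$ and $O(1+\log(1/p))$ further qubits.
\end{lemma}

\section{Faster Search via Randomized Branching and Sparsification}\label{sec:alg}

\subsection{Cubic Polynomials}

We now prove Theorem~\ref{thm:main} from the following key lemma, whose proof is entirely classical and occupies Section~\ref{sec:sparse}. Put
\[
m_0=10^{170},\qquad \gamma=4^{-m_0},\qquad \lambda=\lfloor\gamma n\rfloor .
\]
We assume throughout that $n$ is sufficiently large. By adding a constant number of dummy variables we make $n$ a multiple of $256m_0$. We then replace $f$ by $2^{n+1}f+\sum_{k=1}^n2^{k-1}x_k$. The new polynomial is injective on the cube, and its maximizer also maximizes the old one. Let $x^*$ be this maximizer and $M=f(x^*)$.

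\begin{lemma}\label{lem:key}
For an absolute integer constant $C\ge1$, a random seed of length $O^*(2^{n/1000})$ defines a tree of boxes of depth at most three, with root $\pmo^n$, that has the following properties.
\begin{enumerate}
\item All boxes at depth $j$ have the same number of tables, a constant at least $100$, the same table size, at most $2^{n/1000}$, and hence the same cardinality $V_j$. A box at depth $j\le2$ is either a leaf or is partitioned into $B_j=V_j/V_{j+1}\ge2^\lambda$ children, some of which are \emph{flagged}.
\item Given a box at depth $j\le 2$, a classical circuit of size $O^*(2^{-\lambda}\sqrt{V_j})$ decides whether it is a leaf and computes an auxiliary string. Given this string and an index in $[B_j]$, a circuit of size $O^*(2^{-\lambda}\sqrt{V_{j+1}})$ computes the corresponding child and its flag. These circuits also have size $O^*(2^{n/1000})$, and they can be built from $f$ and the seed within the same bounds.
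\item With probability at least $0.9$, the tree has a box $R$ such that at most a $C2^{-\lambda}$ fraction of the children of $R$ are flagged, and one of the flagged children contains $x^*$.
\end{enumerate}
\end{lemma}

To search a flagged child we need Grover search on a box. Reading the tables in every iteration would cost more than we save, so we read them in stages.

\begin{lemma}\label{lem:grover}
Let $m\ge4$ be a constant. There is a circuit that, given an integer $\tau$ and a box $R$ with $m$ tables of size $2^a\le2^n$, finds $x\in R$ with $f(x)\ge\tau$ with probability at least $1/2$ if such a point exists. It has $O^*(\sqrt{|R|}\,2^{\gamma n/4})$ gates and $O^*(2^a)$ qubits.
\end{lemma}

\begin{proof}
If $a\le\gamma n/4$, pick a uniform index vector, read the point with $O^*(2^a)$ gates, test it, and apply Lemma~\ref{lem:aa} with $p=1/|R|$.

Otherwise let $a'=\lceil a/2\rceil$ and cut each table into chunks of size $2^{a'}$. Pick a uniform chunk of each table, copy these chunks with $O^*(2^a)$ gates, and recurse on their product. Amplify with $p=2^{-m(a-a')}/2$. Since $2^a\le2^{ma'/2}$, copying costs no more than the bound for the recursive call. The total is $O(2^{m(a-a')/2})\cdot O^*(2^{ma'/2+\gamma n/4})$. The recursion has constant depth, so the constant-factor overheads do not accumulate.
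\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Draw the seed classically and put $\varphi=C2^{-\lambda}$. Call a child \emph{selected} if it is flagged or its index is at most $\varphi B_j$, which is an integer. The algorithm in Figure~\ref{fig:search} looks for a point of value at least $\tau$. It checks every point that it returns.

\begin{figure}[ht]
\begin{framed}
\noindent$\mathtt{Search}_j(R,\tau)$, for a box $R$ at depth $j\in\{0,1,2\}$
\begin{enumerate}
\item Compute the auxiliary string of $R$. If $R$ is a leaf, report failure.
\item Let $U$ pick a uniform child and succeed if it is selected. Let $U'$ be $U$ amplified with $p=\varphi$. Amplify, with $p=1/(8\varphi B_j)$, the procedure that runs $U'$ and then applies Lemma~\ref{lem:grover} to the resulting child.
\item If $j<2$, amplify, with $p=1/(2B_j)$, the procedure that picks a uniform child $R'$ and runs $\mathtt{Search}_{j+1}(R',\tau)$.
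\item Return a point of value at least $\tau$ if Line 2 or Line 3 found one.
\end{enumerate}
\end{framed}
\caption{Quantum search in the tree of Lemma~\ref{lem:key}.}\label{fig:search}
\end{figure}

We first bound the number $Q_j$ of gates of $\mathtt{Search}_j$. Let $T_j=O^*(2^{-\lambda}\sqrt{V_{j+1}})$ be the cost of computing a child. Line 2 costs
\[
O\bigl(\sqrt{\varphi B_j}\bigr)\cdot O^*\Bigl(T_j/\sqrt\varphi+\sqrt{V_{j+1}}\,2^{\gamma n/4}\Bigr)
=O^*\Bigl(\sqrt{V_j}\,\bigl(2^{-\lambda}+2^{-\lambda/2+\gamma n/4}\bigr)\Bigr).
\]
Line 1 costs $O^*(2^{-\lambda}\sqrt{V_j})$, and Line 3 costs $O(\sqrt{B_j})(T_j+Q_{j+1})$. Downward induction on $j$ gives $Q_j=O^*(\sqrt{V_j}\,2^{-\gamma n/4})$. So $Q_0=O^*(2^{(1/2-\eps)n})$ with $\eps=\gamma/4$. The amplifications are nested to constant depth, so $O^*(2^{n/1000})$ qubits suffice.

We turn to correctness. Suppose that $\tau\le M$, and that a box $R$ as in Lemma~\ref{lem:key}(3) exists, at depth $j$. Between $\varphi B_j$ and $2\varphi B_j$ of its children are selected. Hence $U'$ outputs the child containing $x^*$ with probability at least $1/(4\varphi B_j)$, and the search of that child succeeds with probability at least $1/2$. So Line 2 succeeds on $R$ with probability at least $1/2$. By induction, Line 3 succeeds with probability at least $1/2$ on every proper ancestor of $R$.

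Thus one run finds a point of value at least $\tau$ with probability at least $0.45$ whenever there is one. Binary search on $\tau$ takes a number of steps polynomial in the input length. Repeating each step polynomially often, with fresh seeds, finds $x^*$ with probability at least $2/3$.
\end{proof}

\subsection{Constraint Satisfaction and Linear Equations}

\begin{proof}[Proof of Corollary~\ref{cor:csp}]
The indicator of a constraint on at most three variables is a polynomial of degree at most three with coefficients in $\frac18\mathbb Z$. Apply Theorem~\ref{thm:main} to eight times the weighted sum of the indicators.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lin}]
Let $p$ be the objective, and let $K$ be an integer larger than twice the sum of the absolute values of its coefficients. If the system has a solution in $\pmo^n$, then every maximizer of $p(x)-K\|Ax-h\|_2^2$ is an optimal solution. This polynomial has degree at most three. For bisection the equation is $\sum_ix_i=0$, and for densest $k$-subgraph it is $\sum_ix_i=2k-n$.
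\end{proof}

\section{Near-optimal Assignments and Sparsification}\label{sec:sparse}

In this section we prove Lemma~\ref{lem:key}. The numbers and sizes of the blocks are
\[
m_2=100,\qquad m_1=10^{14}m_2^6=10^{26},\qquad m_0=10^{14}m_1^6,\qquad b_j=\frac{n}{16^jm_0}\quad(j=0,1,2).
\]
Set $\alpha=2^{-104\lambda}$ and $\delta_0=0$, and for $j=0,1$ set
\[
\rho_j=2\delta_j+(104\cdot2^{m_j}+1)\lambda,\qquad \delta_{j+1}=\delta_j+\rho_j+\lambda+1 .
\]
These are integers, and $\delta_2\le2^{m_0+9}\lambda$. The choice of $\gamma$ therefore gives
\begin{equation}\label{eq:small}
104\lambda,\ \rho_0,\ \rho_1,\ \delta_1\ \le\ \delta_2\ \le\ b_2/100 .
\end{equation}
A \emph{level-$j$ cell} is a box with $m_j$ blocks of $b_j$ variables each and with tables of size $N_j=2^{b_j-\delta_j}$. We regard the whole cube as a level-$0$ cell.

In Steps 1 and 2 we fix $j\in\{0,1\}$ and a level-$j$ cell $R=\{z\}\times Y_1\times\dots\times Y_m$ with blocks $F_i$. We drop the index $j$ and write $t=m_{j+1}$, $b'=b_{j+1}$ and $\delta'=\delta_{j+1}$. The blocks are divided into $r=m/t=10^{14}t^5$ consecutive \emph{groups} of $t$ blocks each.

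\subparagraph*{Step 1: Finding a nearly separable product set}
Consider two points $x,x'\in R$. Let $D_i\subseteq F_i$ be the set of coordinates of block $i$ on which they differ, and let $u_i=x_{D_i}$, so that $x'_{D_i}=-u_i$. Let $c$ be their common part. Fixing $c$ turns $f$ into a polynomial $f_c(d_1,\dots,d_m)$, where $d_i\in\pmo^{D_i}$.

Let $q_i(d_i)$ be the sum of the degree-two terms of $f_c$ that have both variables in $D_i$. For independent uniform signs $\sigma_1,\dots,\sigma_m$ we have
\begin{equation}\label{eq:avg}
\E_\sigma f_c(\sigma_1d_1,\dots,\sigma_md_m)=f_c(0)+\sum_{i=1}^mq_i(d_i).
\end{equation}
Indeed, a monomial survives the averaging only if it has even degree in every block. As its degree is at most three, it is then constant or a term of some $q_i$.

Let $W_i=\{d\in\pmo^{D_i}:(x_{F_i\setminus D_i},d)\in Y_i\}$, and note that $\pm u_i\in W_i$. Order $W_i$ by decreasing $q_i$, breaking ties lexicographically. Call the pair $(x,x')$ \emph{admissible} if $|D_i|\ge b/4$ and $|W_i|\ge2^{|D_i|-\rho}$ for all $i$. In that case let $Z_i$ consist of the first $2^{|D_i|-\rho}$ elements of $W_i$.

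For a group $I$ and $d=(d_i)_{i\in I}$, average out the other blocks:
\[
\bar f_I(d)=\E_\sigma f_c\bigl(d,(\sigma_lu_l)_{l\notin I}\bigr).
\]
For any function $h$ of $d$, put
\[
\partial h(d)=h(d)-\sum_{i\in I}h(d_i,u_{I\setminus i})+(t-1)\,h(u_I).
\]
The function $h-\partial h$ is separable, and $\partial h=0$ if $h$ is separable. The \emph{defect} of $I$ is the maximum of $|\partial\bar f_I(d)|$ over $d\in\prod_{i\in I}Z_i$. So on this product set, $\bar f_I$ differs from a separable function by at most the defect.

\begin{lemma}\label{lem:flat}
Suppose that $f\ge M-\Delta$ on at least an $\alpha$ fraction of $R$. Let $x,x'\in R$ be independent and uniform. With probability at least $\alpha^{2^m}/2$, the pair is admissible and some group has defect at most $\Delta/1000$.
\end{lemma}

\begin{proof}
Call block $i$ \emph{bad} if $|D_i|<b/4$ or if $u_i$ is among the first $2^{|D_i|-\rho}$ elements of $W_i$. Fix $x$ and $x'$ outside $F_i$. The pair $(x_{F_i},x'_{F_i})$ is determined by $u_i$ and the label $(D_i,x_{F_i\setminus D_i})$. The set $W_i$ and its order depend only on the label. The sum of $2^{|D_i|}$ over all labels is $4^b$. Hence at most $4^b(e^{-b/8}+2^{-\rho})\le4^b\,2^{1-\rho}$ of the $4^{b-\delta}$ pairs in $Y_i\times Y_i$ make block $i$ bad. The probability that some block is bad is at most
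\[
m\,2^{2\delta+1-\rho}=2m\,2^{-\lambda}\alpha^{2^m}\le\alpha^{2^m}/2 .
\]
By Lemma~\ref{lem:box}, with probability at least $\alpha^{2^m}/2$ no block is bad and $f_c(\sigma_1u_1,\dots,\sigma_mu_m)\ge M-\Delta$ for all $\sigma$. Fix such a pair. It is admissible, and $q_i(d)\ge q_i(u_i)$ for all $d\in Z_i$. By~\eqref{eq:avg},
\begin{equation}\label{eq:mean}
\E_\sigma\bigl[M-f_c(\sigma_1d_1,\dots,\sigma_md_m)\bigr]\le\Delta\qquad\text{whenever } d_i\in Z_i\cup\{u_i\}\text{ for all }i.
\end{equation}

For every group $I$ choose $d^*_I\in\prod_{i\in I}Z_i$ attaining its defect. The groups are disjoint, so this defines one $d_i^*$ for each block. Take further independent uniform signs $\theta_1,\dots,\theta_m$. Let $X_i=\sigma_id_i^*$ if $\theta_i=1$, and $X_i=\sigma_iu_i$ otherwise. Put
\[
G(\sigma,\theta)=M-f_c(X_1,\dots,X_m).
\]
We have $G\ge0$, because $M$ is the maximum of $f$ over the whole cube. We have $\E G\le\Delta$ by~\eqref{eq:mean}. Each monomial of $G$ involves the signs of at most three blocks, so $G$ has degree at most six. Lemma~\ref{lem:bonami} gives $\Var G\le3^{12}\Delta^2$.

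Let $G_I$ be the conditional expectation of $G$ given $(\sigma_i,\theta_i)_{i\in I}$. The functions $G_I-\E G$ for different groups consist of disjoint sets of terms of $G$. So some group has $\Var G_I\le3^{12}\Delta^2/r$. The polynomial $G_I$ has at most $(3t)^3$ nonconstant terms, and by Cauchy--Schwarz
\begin{equation}\label{eq:sup}
|G_I-\E G|\le(3t)^{3/2}\,3^6\Delta/\sqrt r\qquad\text{at every point.}
\end{equation}

It remains to relate $G_I$ to $\bar f_I$. Let $h(d)=\E f_c(d,(X_l)_{l\notin I})$, so that $G_I=M-h((X_i)_{i\in I})$. In both $h$ and $\bar f_I$, the blocks outside $I$ are independent and symmetric under negation. A monomial that meets these blocks survives the averaging only if it has two variables in one of them, and then it has at most one variable in the blocks of $I$. So $h-\bar f_I$ is affine, and $\partial h=\partial\bar f_I$.

The number $\partial h(d_I^*)$ is a linear combination of values of $G_I$. Its coefficients sum to zero, and their absolute values sum to $2t$. By~\eqref{eq:sup}, the defect of $I$ is at most
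\[
2t\,(3t)^{3/2}\,3^6\Delta/\sqrt{10^{14}t^5}\le\Delta/1000 .\qedhere
\]
\end{proof}

\subparagraph*{Step 2: Lowering the degree on almost all of the cell}
Fix an admissible pair and a group $I$. For $i\in I$, call a set $P\subseteq Y_i$ of size $2^{b'-\delta'}$ a \emph{regular piece} if there are a set $S\subseteq D_i$ of size $b'$ and an assignment $w\in\pmo^{D_i\setminus S}$ such that
\begin{itemize}
\item all elements of $P$ agree outside $S$, and
\item $(y_S,w)\in Z_i$ for every $y\in P$.
\end{itemize}
In other words, $P$ becomes a subset of $Z_i$ once its fixed coordinates are reset.

\begin{lemma}\label{lem:pieces}
In time $O^*(8^b)$ we can partition $Y_i$ into pieces of size $2^{b'-\delta'}$, all but a $2^{-\lambda}$ fraction of which are regular.
\end{lemma}

\begin{proof}
We show that every $Y'\subseteq Y_i$ with $|Y'|\ge2^{-\lambda}|Y_i|$ contains a regular piece. Consider all pairs $(y,v)\in\pmo^{F_i}\times\pmo^{D_i}$. The fraction of them that lie in $Y'\times Z_i$ is at least $2^{-\delta-\lambda-\rho}=2\cdot2^{-\delta'}$. Since $b'\le|D_i|/4$, the fraction that agree on fewer than $b'$ coordinates of $D_i$ is at most $e^{-b/32}$. This is at most $2^{-\delta'}$ by~\eqref{eq:small}.

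For a pair with at least $b'$ agreements, let $S$ be the first $b'$ coordinates of agreement, and give the pair the label $(S,y_{F_i\setminus S},v_{D_i\setminus S})$. Each label that occurs belongs to exactly $2^{b'}$ pairs, one for each common value on $S$. At least a $2^{-\delta'}$ fraction of all pairs are labeled and lie in $Y'\times Z_i$. So some label belongs to at least $2^{b'-\delta'}$ pairs in $Y'\times Z_i$. These pairs have distinct first components, and any $2^{b'-\delta'}$ of those form a regular piece.

Such a label can be found in time $O^*(4^b)$ by sorting. Remove regular pieces until fewer than $2^{-\lambda}|Y_i|$ elements remain, and cut the rest arbitrarily. The sizes are powers of two, so nothing is left over.
\end{proof}

A \emph{child} of $R$ is obtained by choosing one piece for each $i\in I$ and one element of $Y_l$ for each $l\notin I$. The children partition $R$ into boxes with $t$ tables of size $N_{j+1}$. A child is \emph{regular} if all its pieces were extracted as regular pieces. A regular child is a level-$(j+1)$ cell whose blocks are the sets $S$ of its pieces.

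Say that a cell has \emph{degree $k$ with error $\eta$} if, on that cell, $f$ is within $\eta$ of the sum of a separable function and a polynomial of degree at most $k$.

\begin{lemma}\label{lem:degree}
If $R$ has degree $k\ge2$ with error $\eta$ and $I$ has defect $\iota$, then every regular child has degree $k-1$ with error $2\eta+\iota$.
\end{lemma}

\begin{proof}
Let $|f-p-\phi|\le\eta$ on $R$, where $\deg p\le k$ and $\phi$ is separable. Let $(S_i,w_i)_{i\in I}$ belong to the pieces of the child. A point $y$ of the child is determined by $e=(e_i)_{i\in I}$, where $e_i=y_{S_i}$. For a choice of signs $\sigma$ define
\[
y^\sigma=\bigl(c,\ (e_i,w_i)_{i\in I},\ (\sigma_lu_l)_{l\notin I}\bigr).
\]
This point lies in $R$, since $(e_i,w_i)\in Z_i\subseteq W_i$ and $\pm u_l\in W_l$.

The points $y$ and $y^\sigma$ both equal $e$ on $\bigcup_iS_i$, and their other coordinates do not depend on $e$. So the degree-$k$ terms in $e$ cancel in $p(y)-p(y^\sigma)$, which leaves a polynomial of degree at most $k-1$. The function $\phi(y)-\phi(y^\sigma)$ is separable in the $e_i$. Hence $f(y)-\E_\sigma f(y^\sigma)$ is within $2\eta$ of a function of the required form. Finally, $\E_\sigma f(y^\sigma)=\bar f_I((e_i,w_i)_{i\in I})$ is within $\iota$ of a separable function of the $e_i$.
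\end{proof}

\subparagraph*{Step 3: The branching rule}
Let $L_j=2^{(103-j)\lambda}$. The seed consists of independent uniform index vectors in $[N_j]^{m_j}$. For $j=0,1,2$ it has a \emph{level-$j$ sample} of $L_j$ vectors, and for $j=0,1$ it also has $2^{\rho_j}$ \emph{level-$j$ pairs} of vectors. All boxes at depth $j$ use the same vectors. For a box $R$ at depth $j\le2$, let $s(R)$ be the largest value of $f$ on the points of $R$ addressed by the level-$j$ sample.

Figure~\ref{fig:split} defines the tree. Children that are not regular are leaves, and so are all boxes at depth three. All ties are broken by a fixed rule.

\begin{figure}[ht]
\begin{framed}
\noindent$\mathtt{Split}(R)$, for a level-$j$ cell with $j\in\{0,1\}$
\begin{enumerate}
\item Among the admissible level-$j$ pairs and all groups, choose a pair and a group $I$ of least defect. If no pair is admissible, $R$ is a leaf.
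\item Partition $Y_i$ for each $i\in I$ by Lemma~\ref{lem:pieces}, and form the children as in Step 2.
\item Flag a child $R'$ if it is not regular or if $s(R')>s(R)$.
\end{enumerate}
\noindent$\mathtt{Split}(R)$, for a level-$2$ cell
\begin{enumerate}
\item Let $o$ be the first point of $R$. Sort each $Y_i$ by decreasing $f(y,o_{[n]\setminus F_i})$, and cut it into $2^\lambda$ consecutive pieces of equal size.
\item The children are the products of one piece from each table.
\item Flag a child if it uses the first piece of at least one table.
\end{enumerate}
\end{framed}
\caption{The branching rule. Only the children of a cell that are flagged need exhaustive search.}\label{fig:split}
\end{figure}

\subparagraph*{Combining everything}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Part (1) is immediate from the construction, with $V_j=N_j^{m_j}$ for $j\le2$ and $V_3=2^{-100\lambda}V_2$.

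For part (2), the auxiliary string consists of $R$, the value $s(R)$, the chosen group and the pieces. It has length $O^*(2^{b_j})$. For $j\in\{0,1\}$ and $t=m_{j+1}$, each defect can be computed by enumeration in time $O^*(2^{tb_j})$. There are at most $2^{b_j}$ pairs, so the string is computed in time $O^*(2^{(t+1)b_j})$, and hence by a circuit of size $O^*(2^{2(t+1)b_j})$. For $j=2$ a circuit of size $O^*(2^{2b_2})$ suffices. At every level, computing one child and its flag takes time $O^*(2^{b_j})$, and hence a circuit of size $O^*(2^{2b_j})$. By~\eqref{eq:small},
\[
\sqrt{V_j}\ge2^{0.49m_jb_j},\qquad \sqrt{V_{j+1}}\ge2^{3b_j},\qquad \lambda\le b_j\qquad(j=0,1,2).
\]
Together with $m_j\ge10^{14}m_{j+1}$ for $j=0,1$, these give all the size bounds.

For part (3), let $R_0,R_1,\dots$ be the boxes of the tree that contain $x^*$. Whenever $R_j$ is a level-$j$ cell, put $\Delta_j=M-s(R_j)$. Reveal the seed in this order: level-$0$ sample, level-$0$ pairs, level-$1$ sample, level-$1$ pairs, level-$2$ sample. The box $R_j$ is determined before the level-$j$ sample is revealed. We require the following events, for those $j$ for which $R_j$ is a level-$j$ cell.
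\begin{itemize}
\item[(a)] For $j=0,1,2$: we have $f>s(R_j)$ on less than a $100/L_j$ fraction of $R_j$, and $f\ge s(R_j)$ on at least an $\alpha$ fraction.

The first statement fails only if the sample misses the top $100/L_j$ fraction of $R_j$, which has probability at most $e^{-100}$. The second fails only if the sample hits the top $\alpha$ fraction, which has probability at most $L_j\alpha\le0.01$.

\item[(b)] For $j=0,1$: the cell $R_j$ is not a leaf, and the chosen defect $\iota_j$ is at most $\Delta_j/1000$.

Given (a), Lemma~\ref{lem:flat} applies to each of the $2^{\rho_j}\ge2^\lambda\alpha^{-2^{m_j}}$ independent pairs. So (b) fails with probability at most $\exp(-2^{\lambda-1})\le0.01$.

\item[(c)] For $j=0,1$: at most a $C2^{-\lambda}$ fraction of the children of $R_j$ are flagged, where $C=10^4+m_1$.

At most an $m_1 2^{-\lambda}$ fraction of the children are not regular. The children partition $R_j$ evenly. So, given (a) for $R_j$, the expected fraction of children with $s(R')>s(R_j)$ is at most $L_{j+1}\cdot100/L_j=100\cdot2^{-\lambda}$, where the expectation is over the level-$(j+1)$ sample. By Markov's inequality, (c) fails with probability at most $0.01$.
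\end{itemize}
All these events hold with probability at least $0.9$, and we assume that they do.

If $R_1$ is flagged, then $R=R_0$ satisfies part (3). Otherwise $R_1$ is a level-$1$ cell and $\Delta_1\ge\Delta_0$. If $R_2$ is flagged, then $R=R_1$ satisfies part (3). Otherwise $R_2$ is a level-$2$ cell and $\Delta_2\ge\Delta_1$. At most a $100\cdot2^{-\lambda}$ fraction of the children of $R_2$ are flagged, so it suffices to show that $R_3$ is one of them.

The cube has degree three with error $0$. By two applications of Lemma~\ref{lem:degree}, $R_2$ has degree one with error
\[
\eta=2\iota_0+\iota_1\le3\Delta_2/1000 .
\]
That is, $|f(y)-\sum_{i=1}^{100}\phi_i(y_{F_i})|\le\eta$ on $R_2$ for some functions $\phi_i$. Also $\Delta_2>0$. Otherwise, as $f$ is injective, only one point of $R_2$ would have $f\ge s(R_2)$, contrary to (a).

Suppose that $R_3$ is not flagged, and let $P_i$ be the first piece of the $i$-th table of $R_2$. Then $x^*_{F_i}\notin P_i$ for all $i$. By the sorting, every $v\in P_i$ satisfies $f(v,o_{[n]\setminus F_i})\ge f(x^*_{F_i},o_{[n]\setminus F_i})$, and therefore $\phi_i(v)\ge\phi_i(x^*_{F_i})-2\eta$. So every point $y$ of $R_2$ with $y_{F_i}\in P_i$ for all $i$ has
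\[
f(y)\ge M-202\eta\ge M-0.606\,\Delta_2>s(R_2).
\]
These points form a $2^{-100\lambda}$ fraction of $R_2$. This exceeds $100/L_2=100\cdot2^{-101\lambda}$, which contradicts (a). Hence $R_3$ is flagged.
\end{proof}

\section{Further Research}

The most immediate question is the true size of the saving. Most of our loss comes from the exponent $2^m$ in Lemma~\ref{lem:box}. Is there a quantum algorithm for \MC{} running in time $O^*(2^{0.49n})$? Can Grover search be beaten with polynomially many qubits? Our algorithm keeps exponentially large tables in quantum registers.

We also leave degree four open, and with it \textsf{Max-4-SAT}. Lemma~\ref{lem:degree} works in any degree, but the proof of Lemma~\ref{lem:flat} does not: a monomial with two variables in each of two blocks survives the average in~\eqref{eq:avg}. Since $-\sum_iQ_i(x)^2$ is a quartic when the $Q_i$ are quadratic, an extension would in particular beat Grover search for arbitrary systems of integer quadratic equations in Boolean variables.

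Finally, our tree has constant depth and removes interactions only among a small fraction of the variables. It would be interesting to know how far this kind of sparsification can be iterated, and whether dense \MC{} can be solved in time $2^{o(n)}$, classically or quantumly.

\end{document}
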